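# Smoothings with Milnor Number Zero

Claude

*Autonomous unpublished manuscript*

Suppose a normal complex surface singularity $(V,0)$ is deformed to a smooth surface. The part of that surface near $0$ is the Milnor fiber $M$, and its second Betti number is the Milnor number $\mu$ of the smoothing. For a hypersurface singularity $\mu$ is positive. In general it can be zero, as it is for one of the smoothings of the cone over the rational normal quartic. Then $M$ is a rational homology disk, and replacing a resolution of $V$ by $M$ is the rational blowdown of four-manifold topology.

Which singularities have such a smoothing? Stipsicz, Szabó and Wahl [18] restricted the possible resolution graphs and constructed many examples. Bhupal and Stipsicz [3] determined the graphs which occur when $V$ is weighted homogeneous. Wahl conjectured that there are no other examples, so that $\mu=0$ forces $V$ to be weighted homogeneous ([22], [23]). The conjecture does not reduce to a question about Stein fillings, since other links also bound Stein rational homology disks [2].

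In this paper we prove Wahl's conjecture (Theorem 2.5).

We use a formula which resembles Gaffney's multiplicity-polar theorem [7]. Gaffney measures a module which has infinite colength in a free module against a larger module which agrees with it off the origin. He then follows this pair through a family by means of polar varieties. The resulting formula has two correction terms of opposite sign, and it is applied by showing that one of them vanishes. The formula we use has colengths in place of multiplicities. Our pairs consist of the vector fields, or the bivector fields, on $V$ and the submodules of those which extend to the smoothing. If $\beta$ and $\alpha$ are their colengths, then counting the points of a polar curve gives
$$1+\mu=\Delta(V)+\beta-\alpha,$$
where $\Delta(V)$ depends only on $V$. This formula is due to Wahl [23]. Our contribution is to control $\Delta(V)$ and $\alpha$.

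The Main Conjecture of [23] says that if $V$ is not Gorenstein, then $\Delta(V)\ge0$, with equality exactly when $V$ is weighted homogeneous. Wahl proved the equality for weighted homogeneous $V$. He checked the conjecture for some rational singularities and for certain quotients of hypersurfaces, and he had earlier proved its Gorenstein counterpart [21].

In section 1 we derive the formula and prove the Main Conjecture for all $\mathbf Q$-Gorenstein singularities (Theorem 1.7). In section 2 we apply this to rational singularities and to smoothings. In particular we show that $\alpha=0$ when $\mu=0$, using Donaldson's theorem. We end by showing that the Main Conjecture is false without the $\mathbf Q$-Gorenstein hypothesis (Theorem 2.6).

## 1. The Homogeneity Theorem

Throughout, $(V,0)$ is a singular normal surface germ with maximal ideal $\mathfrak m$, and $U=V-\{0\}$. Let $\pi\colon X\to V$ be the minimal good resolution, $E=\sum E_i$ its reduced exceptional curve, and $K$ its canonical class. We regard $X$ as a germ along $E$. Thus for a coherent sheaf on $X$, the space $H^1$ is finite dimensional and $H^2=0$.

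Let $S$ be the bundle of vector fields on $X$ tangent to $E$, and let $\Lambda=\wedge^2S=\mathcal O_X(-K-E)$. Wahl's invariant is
$$\Delta(V)=h^1(\mathcal O_X)-h^1(S)+h^1(\Lambda).$$
Put $T_p=\operatorname{Hom}(\Omega^p_V,\mathcal O_V)$. Then $T_0=\mathcal O_V$, while $T_1$ and $T_2$ are the modules of vector fields and bivector fields on $U$.

**Lemma (1.1)** *If $V$ is not a rational double point, then $H^0(S)=T_1$ and $H^0(\Lambda)=T_2$.*

**Proof.** The surface $X$ is obtained from the minimal resolution $X_0$ by repeatedly blowing up singular points of the reduced exceptional curve. A vector field on $V$ lifts to $X_0$ and is tangent to the exceptional curve [4]. So it vanishes at the singular points of that curve, and lifts through each blowup to a field with the same property.

A nonzero element of $T_2$ is a meromorphic section of $-K_{X_0}$. Write its divisor as $F+R$, where $F$ is exceptional and $R\ge0$ has no exceptional component. Since $K_{X_0}$ is nef, $F\cdot E_i\le0$ for each exceptional curve of $X_0$. Hence either all coefficients of $F$ are positive, or $F=0$. In the second case $K_{X_0}\cdot E_i=0$ for all $i$, and $V$ is a rational double point. So the section vanishes on the exceptional curve. It then vanishes to order at least $2$ at each center, and its lift vanishes on the new curve as well. ∎

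We will use the lemma twice in the following way. Suppose $\Lambda\to S\to\mathcal O_X$ is a complex with $\mathbf C$-linear differentials, whose hypercohomology is finite dimensional with Euler characteristic $e$. The hypercohomology spectral sequence has two rows, and the row of the $H^1$ has Euler characteristic $\Delta(V)$. So the complex of global sections has finite dimensional cohomology, and
$$\chi(T_2\to T_1\to T_0)=e+\Delta(V).\tag{$*$}$$

Setup: Let $f\colon(\mathcal V,0)\to(\mathbf C,0)$ be a smoothing of $V$ with Milnor fiber $M$. Since $b_1(M)=0$ by [9], we have $\chi(M)=1+\mu$. Put $\mathcal T_p=\operatorname{Hom}(\Omega^p_{\mathcal V/\mathbf C},\mathcal O_{\mathcal V})$. These modules have depth at least $2$, so $\mathcal T_p(0)=\mathcal T_p/f\mathcal T_p$ is a submodule of $T_p$. The two agree on $U$, so the pair $(\mathcal T_p(0),T_p)$ has finite colength. The colength is zero for $p=0$, and we set
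$$\beta=\dim T_1/\mathcal T_1(0),\qquad \alpha=\dim T_2/\mathcal T_2(0).$$
By Greuel and Looijenga [8], $\beta$ is the dimension of the smoothing component to which $f$ belongs.

**Lemma (1.2)** *We have $\beta\ge1$.*

**Proof.** The module $\operatorname{Ext}^1(\Omega^1_{\mathcal V/\mathbf C},\mathcal O_{\mathcal V})$ has finite length, and $T_1/\mathcal T_1(0)$ is the kernel of multiplication by $f$ on it. If $\beta=0$, then this module is zero, so the sequence
$$0\to\mathcal O_{\mathcal V}\,df\to\Omega^1_{\mathcal V}\to\Omega^1_{\mathcal V/\mathbf C}\to0$$
splits. This gives a vector field $\xi$ with $\xi(f)=1$. Its flow trivializes the family, which is impossible because $V$ is singular. ∎

The next formula is proved in [23]. We obtain it from a polar curve, using a complex dual to the one which defines the homological index of a 1-form [6].

**Proposition (1.3)** *If $V$ is not a rational double point, then $1+\mu=\Delta(V)+\beta-\alpha$.*

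**Proof.** Choose a cycle $Z=\sum m_iE_i>0$ with $\mathcal O_X(-Z)$ relatively very ample. A general section of this bundle is a function $\ell\in\mathfrak m$ with divisor $Z+R$, where $R$ is smooth and meets $E$ transversely at smooth points of $E$. Let $\Phi$ be the Milnor fiber of $\ell$ on $V$, and let $E_i^\circ$ be $E_i$ with the other components of $E+R$ removed. A'Campo's formula [1] and adjunction give
$$\chi(\Phi)=\sum m_i\,\chi(E_i^\circ)=-Z\cdot(K+E+R)=Z\cdot(Z-K-E).$$

First we work on $X$. Contraction with $d\ell$ defines a complex $\Lambda\to S\to\mathcal O_X$. In suitable local coordinates, $\ell$ is $x^m$ or $x^my$ with $E=\{x=0\}$, or $x^my^n$ with $E=\{xy=0\}$. In each case $S$ maps onto $\mathcal O_X(-Z)$, so the kernel is $\Lambda(Z)$. In particular, $\ell$ has no critical points on $U$. The homology sheaves of the complex are $\mathcal O_Z$ and $\Lambda(Z)|_Z$, so
$$e=\chi(\mathcal O_Z)-\chi(\Lambda(Z)|_Z)=-Z\cdot(Z-K-E)=-\chi(\Phi).$$
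By $(*)$, the contraction complex $T_\bullet$ has Euler characteristic $\Delta(V)-\chi(\Phi)$.

Now extend $\ell$ to $\mathcal V$, and form the contraction complex $\mathcal T_2\to\mathcal T_1\to\mathcal T_0$. Its special fiber is a subcomplex of $T_\bullet$, with colengths $\alpha,\beta,0$. Hence
$$\chi(\mathcal T_\bullet(0))=\Delta(V)-\chi(\Phi)+\beta-\alpha.$$

The homology of $\mathcal T_\bullet$ is supported on the origin and the polar curve $\Gamma$, the closure of the set of critical points of $\ell$ on the smooth fibers of $f$. This support meets $V$ only at $0$, so the homology modules are finite over $\mathbf C\{t\}$. The $\mathcal T_p$ are flat over $\mathbf C\{t\}$, so on every fiber the Euler characteristic is the alternating sum of the ranks of the homology modules. On $M$ the complex is the Koszul complex of the partial derivatives of $\ell$. Thus $\chi(\mathcal T_\bullet(0))$ is the number $m$ of critical points of $\ell|_M$, counted with multiplicity, which is the degree of $\Gamma$ over the base.

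Finally, $\chi(M)=\chi(\Phi)+m$, as in the proof of the Lê–Greuel formula. Indeed, for $|t|\ll\delta\ll1$ the Milnor fiber over $t$ retracts onto its part where $|\ell|\le\delta$. On this part $\ell$ is a fibration away from its critical values, and each critical point attaches as many 2-cells as its multiplicity. The general fiber is a regular fiber of $(f,\ell)$, so it is diffeomorphic to $\Phi$. Combining the three equalities proves the proposition. ∎

To find the sign of $\Delta(V)$ we put a different differential on the same three sheaves. The argument is modeled on Wahl's treatment of the Gorenstein case [21].

Setup: Suppose $V$ is $\mathbf Q$-Gorenstein and not Gorenstein, so the canonical bundle of $U$ has finite order $r>1$. Let $(W,0)\to(V,0)$ be the index one cover. The germ $W$ is normal, and $V=W/G$ for a cyclic group $G$ of order $r$ acting freely on $W'=W-\{0\}$. There is a nowhere vanishing 2-form $\eta$ on $W'$, on which $G$ acts by a faithful character $\epsilon$. A superscript $\epsilon$ will denote the corresponding eigenspace.

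On $U$ the form $\eta$ is multivalued, but its branches differ by constant factors. Contraction with a branch identifies $p$-vector fields with $(2-p)$-forms. The exterior derivative therefore gives a single-valued complex
$$T_2\longrightarrow T_1\xrightarrow{\ \operatorname{div}\ }T_0,\qquad d(\iota_\xi\eta)=(\operatorname{div}\xi)\,\eta .$$
It is isomorphic to $H^0(W',\Omega^\bullet)^\epsilon$. Denote its cohomology by $\mathsf H^0,\mathsf H^1,\mathsf H^2$. We have $\mathsf H^0=0$, because $W'$ is connected and $\epsilon\ne1$.

**Lemma (1.4)** *We have $\Delta(V)=\dim\mathsf H^2-\dim\mathsf H^1$.*

**Proof.** At a point of $E$ choose coordinates with $E=\{x_1\cdots x_j=0\}$, where $j$ is $1$ or $2$. Then $\eta$ is $x^a=x_1^{a_1}\cdots x_j^{a_j}$ times a generator of $\Omega^2_X(\log E)$, with $a_i\in\mathbf Q$. Contraction with $\eta$ identifies $\Lambda,S,\mathcal O_X$ with the terms of $x^a\Omega_X^\bullet(\log E)$, which is closed under $d$. So our complex comes from a complex $\Lambda\to S\to\mathcal O_X$ on $X$.

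Write forms in the basis given by the $dx_i/x_i$ for $i\le j$, together with $dx_2$ if $j=1$. For $i\le j$, the Lie derivative along $x_i\,\partial/\partial x_i$ multiplies a term with coefficient $x^{a+\nu}$ by $a_i+\nu_i$. It is homotopic to zero by Cartan's formula. Hence the complex is quasi-isomorphic to its direct summand on which $a_i+\nu_i=0$ for all $i\le j$. This summand is either zero, or the exterior algebra on the $dx_i/x_i$, tensored with the de Rham complex in $x_2$ if $j=1$.

So the cohomology sheaves have finite dimensional stalks and are locally constant on the smooth part of $E$. At every point of $E$ the alternating sum of their ranks is zero. Therefore the hypercohomology along $E$ is finite dimensional and $e=0$. Now apply $(*)$. ∎

Choose a $G$-equivariant good resolution $Y\to W$, with reduced exceptional curve $D=\sum D_i$. The group $G$ acts on $P=\bigoplus_iH^0(D_i,\Omega^1_{D_i})$. We compare both $\mathsf H^1$ and $\mathsf H^2$ with $P^\epsilon$. The extension of closed forms in the next proof is a case of a theorem of van Straten and Steenbrink [19].

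**Lemma (1.5)** *1) $\dim\mathsf H^1\le\dim P^\epsilon$.*

*2) There is a subspace $Q\subset H^0(Y,K_Y+D)^\epsilon$, of dimension $\dim P^\epsilon$, which injects into $\mathsf H^2$.*

**Proof.** Both parts use the Grauert–Riemenschneider vanishing $H^1(Y,K_Y)=0$.

Let $\theta$ be a closed holomorphic 1-form on $W'$. It is meromorphic on $Y$. The intersection matrix of $D$ is invertible, so $H^1(Y,\mathbf C)\to H^1(W',\mathbf C)$ is onto. Hence $\theta$ has a single-valued meromorphic primitive near each point of $D$. These primitives differ by constants, so their polar parts define a section of $\mathcal O_Z(Z)$ for some cycle $Z>0$ supported on $D$. But $H^0(\mathcal O_Z(Z))$ is dual to $H^1(K_Y|_Z)$, which is a quotient of $H^1(Y,K_Y)=0$. So $\theta$ is holomorphic on $Y$, and restricts to an element of $P$.

If this element is zero, then the local primitives are locally constant on $D$. Normalized to vanish on $D$, they glue to a function $h$ with $dh=\theta$. If $\theta$ is in the $\epsilon$-eigenspace, then so is $h$, by uniqueness. Conversely, an exact form restricts to zero in $P$. This proves 1).

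The residue map $H^0(K_Y+D)\to H^0(\omega_D)$ is onto and equivariant, and $P\subset H^0(\omega_D)$. Let $Q$ be a lift of $P^\epsilon$ to the $\epsilon$-eigenspace. Suppose $\varphi\in Q$ is exact on $W'$. If $\gamma$ is a loop in $D_i$ which misses the nodes of $D$, then the integral of $\varphi$ over the tube around $\gamma$ is zero. This integral is $2\pi\sqrt{-1}\int_\gamma\operatorname{Res}\varphi$. So on each $D_i$ the residue is a holomorphic form with no periods. Hence it vanishes, and $\varphi=0$. ∎

Every $\xi\in T_1$ preserves $\mathfrak m$, since $0$ is an isolated singular point. We call $\xi$ *nilpotent* if it acts nilpotently on $\mathfrak m/\mathfrak m^2$. It then acts nilpotently on every $\mathcal O_V/\mathfrak m^n$. We will use the theorem of Scheja and Wiebe [16] that *a normal surface singularity with a derivation which is not nilpotent is weighted homogeneous.*

**Lemma (1.6)** *If $\xi$ is nilpotent, then $\operatorname{div}\xi\in\mathfrak m$.*

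**Proof.** The image of $(\Omega_V^2)^{\otimes r}$ in $\mathcal O_V\,\eta^r$ is $I\eta^r$, where $I$ is an ideal of finite colength. It is preserved by the Lie derivative $L_\xi$, and
$$L_\xi(u\eta^r)=(\xi u+ru\operatorname{div}\xi)\,\eta^r.$$
So $\xi$ preserves $I$, and it acts nilpotently on $I/\mathfrak mI$. On this nonzero space $L_\xi$ acts as $\xi+r\operatorname{div}\xi(0)$. But the space is also a quotient of $(\wedge^2(\mathfrak m/\mathfrak m^2))^{\otimes r}$, on which $L_\xi$ is nilpotent. Hence $\operatorname{div}\xi(0)=0$. ∎

**Theorem (1.7)** (Homogeneity Theorem) *Suppose $V$ is $\mathbf Q$-Gorenstein and not Gorenstein. Then $\Delta(V)\ge0$, with equality if and only if $V$ is weighted homogeneous.*

**Proof.** Lemma 1.5 gives $\dim\mathsf H^1\le\dim P^\epsilon\le\dim\mathsf H^2$, so $\Delta(V)\ge0$ by Lemma 1.4. Wahl [23] proved that $\Delta(V)=0$ for every weighted homogeneous $V$ which is not Gorenstein.

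Suppose $\Delta(V)=0$. Then $Q$ maps onto $\mathsf H^2$, so
$$\eta=h\eta+d(\iota_\xi\eta)$$
for some $\xi\in T_1$ and some $h\in\mathcal O_V$ with $h\eta\in Q$. Thus $\operatorname{div}\xi=1-h$. If $h(0)=0$, then $\xi$ is not nilpotent by Lemma 1.6, and $V$ is weighted homogeneous.

Suppose $h(0)\ne0$. Then $\eta$ has at most simple poles along $D$, so $W$ is Gorenstein and log canonical. Such a germ is smooth, a rational double point, a cusp, or simple elliptic ([10], section 4.1). Since $Q\neq0$, some $D_i$ has positive genus, so $W$ is the cone over an elliptic curve.

Let $v$ be the order of vanishing along that curve. The Euler derivation $\zeta$ of the cone satisfies $v(\zeta u-v(u)u)>v(u)$ for all $u\ne0$. Since $v$ is $G$-invariant, the same holds for the average $\bar\zeta$ of the conjugates of $\zeta$, which is a derivation of $\mathcal O_V$. For $0\ne u\in\mathfrak m$ we get $v(\bar\zeta^{\,n}u)=v(u)$ for all $n$. So $\bar\zeta$ is not nilpotent, and again $V$ is weighted homogeneous. ∎

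**Corollary (1.8)** *With the hypotheses of Theorem 1.7, every smoothing of $V$ satisfies $1+\mu\ge\beta-\alpha$, with equality if and only if $V$ is weighted homogeneous.*

**Proof.** Combine Proposition 1.3 and Theorem 1.7. ∎

## 2. Applications

We first give two direct consequences of section 1. Next we treat smoothings with $\mu=0$, where the work lies in showing that $\alpha$ vanishes. Last we show that the hypothesis of Theorem 1.7 cannot be dropped.

The first result is the Rational Conjecture of [23].

**Theorem (2.1)** *Suppose $V$ is a rational singularity which is not a double point. Then $h^1(S)\le h^1(\mathcal O_X(-K-E))$, with equality if and only if $V$ is weighted homogeneous.*

**Proof.** The divisor class group of $V$ is finite [11], so $V$ is $\mathbf Q$-Gorenstein. It is not Gorenstein, and $h^1(\mathcal O_X)=0$. Apply Theorem 1.7. ∎

The next statement is proved in [23] for quotients of hypersurfaces.

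**Corollary (2.2)** *Suppose $V$ is not Gorenstein, and the total space $\mathcal V$ of a smoothing is the quotient of a Gorenstein germ by a finite cyclic group acting freely off the origin. Then $\mu\ge\beta-1$, with equality if and only if $V$ is weighted homogeneous.*

**Proof.** The canonical class of $\mathcal V$ is torsion, hence so is that of $V$. The module $\mathcal T_2$ is isomorphic to an eigenspace of the local ring of the cover, so it has depth $3$. Hence $\mathcal T_2(0)$ has depth $2$ and equals $T_2$. So $\alpha=0$, and Corollary 1.8 applies. ∎

Setup: Suppose $V$ has a smoothing with $\mu=0$. The inequality $2h^1(\mathcal O_X)\le\mu$ of [17] shows that $V$ is rational. So $E$ is a tree of smooth rational curves; let $s$ be their number. The link $\Sigma$ is a rational homology sphere, and $M$ is a rational homology disk. Since a hypersurface singularity has $\mu>0$, the germ $V$ is not a double point.

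Consider the integral cycles $F$ on $E$ such that $(K+F)\cdot E_i\le0$ for all $i$. They form a nonempty set which is closed under taking minima. The set is bounded below, because the intersection form is negative definite. From now on $F$ denotes its smallest element.

**Lemma (2.3)** *In this setup, $2\alpha=3K\cdot F+F^2-2s$.*

**Proof.** If a nonzero element of $T_2$ has divisor $F'+R$ as a section of $-K$, with $F'$ its exceptional part, then $(K+F')\cdot E_i=-R\cdot E_i\le0$. So $F'\ge F$, and $\pi_*\mathcal O_X(-K-F)=T_2$. Also $R^1\pi_*\mathcal O_X(-K-F)=0$, because a nef line bundle on a resolution of a rational singularity has no $H^1$ ([11], Theorem 12.1).

By Looijenga's globalization theorem [12], the smoothing is the germ at a point of a flat projective family of surfaces $\overline V_t$, which is smooth along the rest of $\overline V_0$. Let $\overline X\to\overline V_0$ be the resolution extending $\pi$. Fix a small $t\ne0$, and let $K_t$ be the canonical class of $\overline V_t$.

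By flatness and rationality, $\chi(\mathcal O_{\overline V_t})=\chi(\mathcal O_{\overline X})$. The topological Euler characteristic of $\overline X$ exceeds that of $\overline V_t$ by $\chi(E)-\chi(M)=s$. So Noether's formula gives $K_t^2=K_{\overline X}^2+s$.

The sheaf $\mathcal T_2$ is defined on the whole family and is flat over the base. Its special fiber has colength $\alpha$ in $T_2$. By Riemann–Roch,
$$\alpha=\chi(\overline X,-K_{\overline X}-F)-\chi(\overline V_t,-K_t)=\tfrac12(K_{\overline X}+F)\cdot(2K_{\overline X}+F)-K_t^2 .$$
Substituting the value of $K_t^2$ gives the result. ∎

Donaldson's theorem [5] says that the intersection form of a closed, oriented, smooth four-manifold, if negative definite, is diagonalizable over $\mathbf Z$. There is no condition on the fundamental group. In [18] it was applied to the manifold $N$ below in order to restrict the resolution graph. We apply it to one particular characteristic class.

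**Proposition (2.4)** *If $\mu=0$, then $\alpha=0$.*

**Proof.** Take $X$ and $M$ to be compact with boundary $\Sigma$, and let $N=X\cup_\Sigma(-M)$. Then $H_2(N,\mathbf Q)=H_2(X,\mathbf Q)$, so $N$ is negative definite of rank $s$.

Along $\Sigma$, the outward normals identify both $TX$ and $TM$ with $T\Sigma\oplus\mathbf R$. The two complex structures on this bundle are homotopic, since $f$ is a submersion along $\Sigma$. So $TX$ and $TM$ glue to a complex bundle $\mathcal E$ of rank $2$ on $N$.

The bundle $TN$ is glued from the same pieces, but with the normal direction reversed. Add a trivial real line to it, and change the sign of this line over $M$. The gluing map becomes a rotation through $180^\circ$ of a trivial plane, which is homotopic to the identity. Hence $TN$ and $\mathcal E$ are stably isomorphic as real bundles.

It follows that $\kappa=-c_1(\mathcal E)$ reduces to $w_2(N)$ modulo $2$. It restricts to $K$ on $X$. Extending the outward normal over $X$ and $M$ and counting zeros gives $c_2(\mathcal E)=\chi(X)-\chi(M)=s$. The signature theorem now reads
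$$-3s=p_1(N)=\kappa^2-2s,$$
so $\kappa^2=-s$.

Regard $F$ as a class in $H^2(N,\mathbf Z)$ by Poincaré duality, and put $c=3\kappa+2F$. By Lemma 2.3,
$$c^2=-9s+4(3K\cdot F+F^2)=8\alpha-s.$$
On the other hand, $c$ is characteristic. So all $s$ of its coordinates in a diagonal basis of $H^2(N,\mathbf Z)/\text{torsion}$ are odd, and $c^2\le-s$. Thus $\alpha\le0$. Since $\alpha$ is a colength, it is zero. ∎

**Theorem (2.5)** *A normal surface singularity which has a smoothing with Milnor number zero is weighted homogeneous. Every smoothing component with Milnor number zero has dimension one.*

**Proof.** By Propositions 1.3 and 2.4,
$$1=\Delta(V)+\beta.$$
The singularity is rational and not a double point, so Theorem 1.7 applies and $\Delta(V)\ge0$. By Lemma 1.2, $\beta\ge1$. Hence $\beta=1$ and $\Delta(V)=0$. By Theorem 1.7 again, $V$ is weighted homogeneous. ∎

Consequently, the resolution graphs of singularities with a rational homology disk smoothing are exactly those already known. They are the graphs of the cyclic quotients of type $p^2/(pq-1)$ ([13], [20]) and the star-shaped graphs listed in [3].

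The divergence in section 1 exists because the canonical bundle of $U$ has finite order. Without that hypothesis, both the inequality in Wahl's Main Conjecture and its characterization of equality fail.

**Theorem (2.6)** *For every integer $\rho\ge1$ there is a normal surface singularity $V$, neither Gorenstein nor weighted homogeneous, with $\Delta(V)=1-\rho$.*

**Proof.** Choose integers $q\ge\max(1,\rho-1)$ and $n>2q$. Let $C$ be a hyperelliptic curve of genus $g=2n+q+1$, with hyperelliptic line bundle $H$ and tangent bundle $T=H^{-2n-q}$. Put $L=H^n$. For reasons of degree,
$$H^1(L^k)=0\ \ (k\ge3),\qquad H^0(T\otimes L^k)=0\ \ (k\le2),\qquad H^1(T\otimes L^k)=0\ \ (k\ge5).$$

The space $H^0(L)$ consists of the binary forms of degree $n$. The spaces $H^1(L)$ and $H^1(L^2)$ are dual to the binary forms of degrees $n+q$ and $q$. Let $c\in H^1(L)$ be a sum of evaluations at $\rho$ distinct points of $\mathbf P^1$. Then multiplication by $c$ from $H^0(L)$ to $H^1(L^2)$ has rank $\rho$.

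Represent $c$ by a cocycle $c_{ij}$, and glue local copies of the total space of $L$ by the translations $w_i=w_j+c_{ij}$. Adding a section $E$ at infinity gives a ruled surface, with projection $p$ to $C$, in which $E$ has conormal bundle $L$. Let $X$ be the germ of this surface along $E$, and let $V$ be obtained by contracting $E$. Then $X$ is the minimal good resolution of $V$. Since $\deg L$ does not divide $2g-2$, adjunction shows that $V$ is not Gorenstein.

We compute cohomology by filtering by the order of vanishing along $E$. With $y_i=1/w_i$ we have $y_j^k=y_i^k(1+kc_{ij}y_i+\cdots)$ for every integer $k$. So, for a line bundle $B$ on $C$, the connecting map of
$$0\to B\otimes L^{k+1}\to (p^*B)(-kE)|_{2E}\to B\otimes L^k\to0$$
is multiplication by $kc$, up to sign.

Let $A\subset S$ be the bundle of vertical fields. Those which vanish twice along $E$ are generated by the translations, so $A=(p^*L)(E)$. We have
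$$0\to A\to S\to p^*T\to0,\qquad \Lambda=A\otimes p^*T.$$

Both $\mathcal O_X$ and $A$ have graded pieces $L^k$, $k\ge0$. Put $b=g+h^1(L)+h^1(L^2)$. For $\mathcal O_X$, the constants extend and the map $H^0(L)\to H^1(L^2)$ has rank $\rho$. So $h^1(\mathcal O_X)=b-\rho$. For $A$, the section $1$ of $A|_E$ is obstructed by $c\ne0$, while all of $H^0(L)$ extends to $A(-E)=p^*L$. So $h^1(A)=b-1$.

Both $p^*T$ and $\Lambda$ have graded pieces $T\otimes L^k$. The only connecting map which can be nonzero goes from $H^0(T\otimes L^3)$ to $H^1(T\otimes L^4)$. It is multiplication by $3c$ for $p^*T$ and by $2c$ for $\Lambda$. Hence $h^1(p^*T)=h^1(\Lambda)$.

Every section of $p^*T$ vanishes to order $3$ along $E$. So the map $H^0(p^*T)\to H^1(A)$ factors through $H^1(A(-3E))=0$, and $h^1(S)=h^1(A)+h^1(p^*T)$. Therefore
$$\Delta(V)=h^1(\mathcal O_X)-h^1(A)=1-\rho.$$

If $V$ were weighted homogeneous, it would be the cone over $(C,L)$, and $h^1(\mathcal O_X)$ would equal $b$ ([14], [15]). Since $\rho\ge1$, it is not. ∎

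The smallest of these examples have $g=8$ and $E^2=-6$. Our results do not decide the Main Conjecture for surfaces in $\mathbf C^4$ which are not $\mathbf Q$-Gorenstein.
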